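# Regularity and minimal generators of ideals of Dynkin quiver orbit closures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the minimal free resolution of an orbit closure in a representation space of a Dynkin quiver. We give a formula for its Castelnuovo–Mumford regularity, valid for every Dynkin type, orientation and characteristic. For source–sink quivers in characteristic zero, it says that twice the regularity is the dimension of the dual orbit minus the codimension of the orbit. In characteristic zero we also determine the first term of the resolution as a representation of the base change group. This extends Lőrincz's description of the minimal generators from the equioriented $\mathbb A_3$ quiver to all Dynkin quivers.

## Introduction

Lascoux's resolution [Las78] describes the syzygies of determinantal varieties, which are the orbit closures of the $\mathbb A_2$ quiver. The Kempf–Lascoux–Weyman technique carries this over to 1-step orbit closures [Sut13, LW19]. Lőrincz treated the first case beyond these, the equioriented $\mathbb A_3$ quiver. He expressed the terms of the minimal free resolution through cohomology groups on 2-step flag varieties, and he found the minimal generators of the ideals [Lőr21, Theorems 4.1 and 4.2].

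In this paper we study both ends of the minimal free resolution $F_\bullet$ of an arbitrary orbit closure $\overline O_M\subset R=\operatorname{Rep}(Q,\mathbf d)$ of an arbitrary Dynkin quiver.

Our first result, Theorem 4.1, gives the top degree of the last term, and hence the regularity. If every vertex is a source or a sink and the characteristic is zero, it reads
$$\operatorname{reg}\Bbbk[\overline O_M]=\tfrac12\bigl(\dim O_M+\dim O_M^\vee-\dim R\bigr),$$
where $O_M^\vee\subset R^*$ is the dual variety. Other orientations give a sum of similar terms. For the equioriented $\mathbb A_n$ quiver the formula counts matchings of segments (Corollary 4.3).

Our second result, Theorem 4.4, determines $F_1$ in characteristic zero. There is one family of generators for each non-projective indecomposable $X$. Its multiplicities are read off from a linear system on a vector space that depends only on $X$. In type $\mathbb A$ we list a minimal generating set of minors, in every characteristic (Proposition 4.6). Minimal generators were found for 1-step orbit closures of type $\mathbb A$ in [LW19], where the general problem is raised. We do not determine the remaining Betti numbers, and we give no general counting rule for the linear systems in types $\mathbb D$ and $\mathbb E$.

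In type $\mathbb A$, the regularity is implicit in the known $K$-polynomials (see [KKR19]). It has been computed for matrix Schubert varieties [PSW24] and for 321-avoiding Kazhdan–Lusztig varieties [Rob23]. Our arguments need two auxiliary facts: orbit closures are Cohen–Macaulay, and their ideals are generated by minors. The first is proved for types $\mathbb A$ and $\mathbb D$ in [AFK81, BZ01, BZ02], and the second for type $\mathbb A$ in [LM98, RZ13]. We include proofs for all types.

Section 1 sets up the category of path matrices and the invariant theory that we use. Section 2 constructs a desingularization and computes its canonical bundle. Section 3 finds the sections of line bundles on it, using Teleman's weight argument [Tel00]. Section 4 contains the two main theorems and examples.

## 1. Preliminaries

The field $\Bbbk$ is algebraically closed, of any characteristic unless stated otherwise.

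### 1.1. Quivers

Let $Q$ be a Dynkin quiver, with simple representations $S_x$ and Auslander–Reiten translation $\tau$ (see [ASS06]). Fix spaces $V_x=\Bbbk^{d_x}$ and put
$$R=\bigoplus_{x\to y}\operatorname{Hom}(V_x,V_y),\qquad G=\prod_x\operatorname{GL}(V_x),\qquad A=\Bbbk[R].$$
Let $\mathfrak m\subset A$ be the ideal of the origin. Fix $M\in R$. Let $I$ be the ideal of $\overline O_M$, and let $c=\dim\operatorname{Ext}^1(M,M)$ be its codimension. We write $F_\bullet$ for the minimal free resolution of $A/I$. The regularity of $A/I$ is the largest $j$ such that some $F_i$ has a generator of degree $i+j$.

Since $Q$ is a tree, there is a function $\operatorname{ht}:Q_0\to\mathbb N$ with minimum $0$ that increases by one along each arrow. The one-parameter subgroup $(z^{\operatorname{ht}x})_x$ of $G$ acts on $R$ by scaling, so it induces the grading of $A$.

### 1.2. Path matrices

Let $\mathcal A$ be the additive path category of $Q$. Its objects are formal sums of vertices. Its morphisms, called *path matrices*, are matrices of linear combinations of paths. A representation $V$ is an additive functor on $\mathcal A$. A path matrix $f:a\to b$ is a projective presentation of a representation $C_f$, with $\ker V(f)=\operatorname{Hom}(C_f,V)$. Put
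$$r(f)=\operatorname{rank}M(f).$$
These ranks determine $M$ up to isomorphism.

Path matrices form a Krull–Schmidt category, in which a morphism $(g,h):f\to f'$ is a commutative square $hf=f'g$. The indecomposable objects are $x\to0$, $0\to x$, the identities $1_x$, and the minimal presentations $f_X:a_X\to b_X$ of the non-projective indecomposables $X$.

Let $\mathcal B$ be the quotient by the squares with zero diagonal, or equivalently by the objects $x\to 0$ and $0\to x$. This is the category studied in [CFR14], where its quiver and relations are identified with those of [HL15]. Its Gabriel quiver $\Gamma$ has the vertices $f_X$ and $1_x$. We call the latter *frozen*.

The functor $a\mapsto1_a$ embeds $\mathcal A$ fully in $\mathcal B$. Each $f:a\to b$ has canonical morphisms
$$1_a\xrightarrow{\ \pi_f\ }f\xrightarrow{\ \iota_f\ }1_b$$
with composite $f$. Every morphism from a frozen vertex to $f$ factors through $\pi_f$, and dually for $\iota_f$.

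We attach two path matrices $\partial,\partial'$ to $M$ by
$$V(\partial):\bigoplus_x\operatorname{Hom}(M_x,V_x)\to\bigoplus_{\alpha:x\to y}\operatorname{Hom}(M_x,V_y),\qquad \psi\mapsto(V_\alpha\psi_x-\psi_yM_\alpha)_\alpha,$$
$$V(\partial'):\bigoplus_{\alpha:x\to y}\operatorname{Hom}(M_y,V_x)\to\bigoplus_x\operatorname{Hom}(M_x,V_x),\qquad \eta\mapsto\Bigl(\sum_{\alpha\text{ into }x}V_\alpha\eta_\alpha-\sum_{\alpha\text{ out of }x}\eta_\alpha M_\alpha\Bigr)_x.$$
Their kernels are $\operatorname{Hom}(M,V)$ and $\operatorname{Ext}^1(V,M)^*\cong\operatorname{Hom}(\tau^{-1}M,V)$.

For a vertex $v$ of $\Gamma$, let $\mathrm{out}_v:v\to E_v^+$ and $\mathrm{in}_v:E_v^-\to v$ collect the arrows out of and into $v$. For $v=f_X$, put $v^\pm=f_{\tau^{\pm1}X}$ when this is a vertex of $\Gamma$. In all other cases put $v^\pm=0$.

**Lemma 1.1.**

1. *The quiver $\Gamma$ is acyclic, and $\mathcal A(b_X,a_X)=0$ for every $X$.*
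2. *The relations of $\mathcal B$ are generated by elements $\mathrm{in}_{v^+}\,\theta_v\,\mathrm{out}_v$, one for each $v$ with $v^+\ne0$. Here $\theta_v$ is an invertible path matrix of $\Gamma$.*
3. *The multiplicity of $v$ as a summand of $\partial'$ is $r(E_v^+)$ if $v$ is frozen, and otherwise it is*
$$m_v:=r(E^+_v)-r(v^+)-r(v).$$
*The same holds for $\partial$, with the superscript $+$ replaced by $-$.*

*Proof.* The map of projectives given by $f_X$ is injective. Hence a morphism $f_X\to f$ that induces the zero map $C_f\to X$ factors through $\iota_{f_X}$.

(1) Order the indecomposable representations so that $X\le Y$ when $\operatorname{Hom}(Y,X)\neq0$, and $X<Y$ when $\operatorname{Ext}^1(X,Y)\ne0$. Put $f_X$ in the place of $X$, and put $1_x$ immediately before $S_x$. An arrow $x\to y$ gives $S_x<S_y$. If $x$ occurs in $a_X$ and $y$ occurs in $b_X$, then $S_x\le X<S_y$. Together with the first remark, this shows that nonzero non-isomorphisms between indecomposables of $\mathcal B$ go strictly forward. Both claims follow.

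(2) Let $v=f_X$. The horseshoe lemma turns the almost split sequence ending in $X$ into a termwise split sequence $f_X\to e\to f_{\tau X}$ of path matrices. The last term has the form $x\to0$ if $\tau X$ is projective.

This sequence is again almost split (cf. [Bau04]). Indeed, a non-section $f_X\to f$ induces a non-retraction $C_f\to X$, which lifts to $C_e$. After subtracting a morphism through $e$, the given morphism therefore factors through $\iota_{f_X}$. The latter extends to $e$ by the termwise splitting. The dual property follows as usual, because $f_{\tau X}$ has a local endomorphism ring.

Thus the sequence gives minimal presentations of the simple functors at its two ends, and this remains true in $\mathcal B$. Its two maps are therefore isomorphic to $\mathrm{out}_v$ and, if $v^+\neq0$, to $\mathrm{in}_{v^+}$. This defines $\theta_v$. Moreover, a morphism killing $\mathrm{out}_v$ factors through $e\to v^+$.

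For $v=1_x$, let $e$ be the path matrix $x\to\bigoplus_{x\to y}y$. Composition with $\pi_e$ preserves diagonals, and it identifies $\mathcal B(e,-)$ with the radical of $\mathcal B(1_x,-)$. So $E_v^+\cong e$, and no nonzero morphism kills $\mathrm{out}_v$.

Every relation starting at $v$ factors through $\mathrm{out}_v$, so (2) follows by descending induction on $v$.

(3) For $v=f_X$, the sequence above gives
$$m_v=\dim\operatorname{Hom}(X\oplus\tau X,M)-\dim\operatorname{Hom}(C_e,M).$$
This is the multiplicity of $\tau X$ in $M$, hence of $X$ in $C_{\partial'}=\tau^{-1}M$. The multiplicity of $1_x$ in $\partial'$ is $\operatorname{rank}S_x(\partial')$, which is the rank of $M_x\to\bigoplus_{x\to y}M_y$. Finally, passing to $Q^{\mathrm{op}}$ and $M^*$ reverses $\Gamma$ and the almost split sequences, and it interchanges $\partial$ and $\partial'$. ∎

### 1.3. Invariants

The next theorem applies to any acyclic quiver with spaces $U_v$ and a set of frozen vertices. Let $H$ be the product of the groups $\operatorname{GL}(U_v)$ over the non-frozen vertices.

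**Theorem 1.2.**

1. *The $H$-semi-invariants on the representation space are spanned by the determinants of square matrices*
$$\begin{pmatrix}U(\phi)&B\\ C&D\end{pmatrix}:U(s)\oplus\Bbbk^p\to U(s')\oplus\Bbbk^{p'}.\tag{1}$$
*Here $\phi:s\to s'$ is a path matrix between sums of non-frozen vertices. The columns of $B$ are linear combinations of columns of paths starting at frozen vertices, and dually for the rows of $C$. The entries of $D$ are linear combinations of $1$ and of entries of paths between frozen vertices.*
2. *In characteristic zero, the $H$-invariants are generated by the entries of the paths with frozen ends and no frozen interior vertex. The relations are generated by the $(\dim U_v+1)$-minors, for non-frozen $v$, of the block matrix formed by all such paths through $v$.*

Part (1) is the theorem of [DW00, DZ01], after replacing the frozen vertices by one source and one sink of dimension one. Part (2) follows by polarization from the two fundamental theorems for mixed tensors [Pro76], applied at each vertex. No traces occur, since there are no oriented cycles.

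## 2. A desingularization and its canonical bundle

For each vertex $v$ of $\Gamma$, take a space $U_v$ of dimension $r(v)$, with $U_{1_x}=V_x$. Let $\widehat R$ be the resulting representation space of $\Gamma$. It carries an action of $H\times G$. Put $N=\bigoplus_vU_v\otimes U_{v^+}^*$. The relations in Lemma 1.1(2) define an equivariant map $\mu:\widehat R\to N^*$.

Let $\widehat R^s$ be the open set where $U(\mathrm{out}_v)$ is injective for all non-frozen $v$, and put
$$Z=(\mu^{-1}(0)\cap\widehat R^s)/H.$$
This is a graded quiver variety in the sense of [Nak01, HL15]. Restriction from $\mathcal B$ to $\mathcal A$ gives a map $q:Z\to R$. A character $\chi$ of $H\times G$ defines a $G$-equivariant line bundle $\mathcal L_\chi$ on $Z$.

**Proposition 2.1.** *The scheme $Z$ is smooth and $q$ is projective. The subset $q^{-1}(O_M)$ is open and maps isomorphically to $O_M$. There is a $G$-equivariant isomorphism*
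$$\omega_Z\cong\det U(\partial')\otimes\det U(\partial)^{-1}.$$

*Proof.* The relation ending at $v^+$ has the form $U(\mathrm{in}_{v^+})\circ U(\theta_v\mathrm{out}_v)$, and its second factor is injective on $\widehat R^s$. The arrows into $v^+$ occur neither in that factor nor in relations ending earlier. Hence $d\mu$ is block triangular with surjective diagonal blocks, and $\mu$ is smooth on $\widehat R^s$.

On $\mu^{-1}(0)$, descending induction shows that all $U(\mathrm{out}_{f_X})$ are injective exactly when all $U(\iota_{f_X}):U_{f_X}\to V(b_X)$ are. Therefore $Z$ is the closed subscheme of
$$R\times\prod_X\operatorname{Gr}(r(f_X),V(b_X))$$
defined by $V(h)U_v\subset U_w$ for all $(g,h):v\to w$. The scheme $\mu^{-1}(0)\cap\widehat R^s$ is its frame bundle. So $Z$ is smooth and $q$ is projective.

The conditions include $\operatorname{Im}V(f_X)\subset U_{f_X}$. Equality for all $X$ is an open condition, and it holds exactly when $V\cong M$. On this open set, taking images is inverse to $q$.

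By adjunction, $\omega_Z$ is given by the character $\det\widehat R^*\otimes\det N^*$. The exponent of $\det U_v$ in it is
$$r(E_v^+)-r(v^+)-r(E_v^-)+r(v^-).$$
By Lemma 1.1(3), this is the multiplicity of $v$ in $\partial'$ minus its multiplicity in $\partial$. ∎

## 3. Cohomology of line bundles

Call a character $\chi=\bigotimes_v(\det U_v)^{k_v}$ *admissible* if $k_v\le m_v$ for all non-frozen $v$. By Lemma 1.1(3), the characters of $\mathcal O_Z$ and $\omega_Z$ are admissible.

**Proposition 3.1.** *If $\chi$ is admissible, then $H^i(Z,\mathcal L_\chi)=0$ for $i>0$, and*
$$(\Bbbk[\widehat R]\otimes\chi)^H\to H^0(Z,\mathcal L_\chi)$$
*is surjective. In characteristic zero, its kernel is the image of $(\Bbbk[\widehat R]\otimes N\otimes\chi)^H$.*

*Proof.* Let $K^\bullet$ be the Koszul complex of $\mu$ twisted by $\chi$, so that $K^{-j}=\mathcal O_{\widehat R}\otimes\bigwedge^jN\otimes\chi$. Its $H$-equivariant hypercohomology on $\widehat R^s$ is $H^\bullet(Z,\mathcal L_\chi)$. We first show that each $K^{-j}$ has the same equivariant cohomology on $\widehat R$ as on $\widehat R^s$.

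Impose the injectivity conditions one vertex at a time, starting from the last. At the step for $v$, put $u=r(v)$ and $e=r(E_v^+)$. The removed locus is the union of the smooth strata $Y_l$, $l\geq1$, on which $\ker U(\mathrm{out}_v)$ has dimension $l$. Let $\mathcal N$ be the normal bundle of $Y_l$. The local cohomology sheaf of $K^{-j}$ along $Y_l$ has an exhaustive filtration with quotients
$$\mathcal F=\operatorname{Sym}^k\mathcal N\otimes\det\mathcal N\otimes\textstyle\bigwedge^jN\otimes\chi,\qquad k\ge0.$$
It suffices to show that these have no equivariant cohomology.

Fix an $l$-dimensional subspace $L\subset U_v$, with stabilizer $P\subset H$. Then $Y_l=H\times^PY$, where $Y$ is the locus with kernel $L$. Let $\lambda$ be the one-parameter subgroup with weight $1$ on $L$ and weight $0$ on a complement.

No condition has yet been imposed on the arrows into $v$. Thus $Y=Y'\times\operatorname{Hom}(U(E_v^-),U_v)$, where $\lambda$ fixes $Y'$ and functions on the second factor have nonpositive weights. The bundle
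$$\mathcal N|_Y=\operatorname{Hom}(L,\operatorname{coker}U(\mathrm{out}_v))$$
comes from $Y'$, and it has weight $-1$ and rank $l(e-u+l)$. The weights of $\bigwedge^jN\otimes\chi$ are at most $l(r(v^+)+k_v)\le l(e-u)$. Hence all weights of $H^\bullet(Y,\mathcal F)$ are at most $-l^2$.

Functions on the unipotent radical $P_u=\operatorname{Hom}(U_v/L,L)$ have nonpositive weights. So the Hochschild complex of $P_u$ with coefficients in $H^\bullet(Y,\mathcal F)$ has no $\lambda$-invariants. The Hochschild–Serre spectral sequence gives $H^\bullet(P,H^\bullet(Y,\mathcal F))=0$, as required.

We obtain a spectral sequence
$$H^i\bigl(H,\ \Bbbk[\widehat R]\otimes\textstyle\bigwedge^jN\otimes\chi\bigr)\ \Longrightarrow\ H^{i-j}(Z,\mathcal L_\chi).$$
In characteristic zero only $i=0$ occurs, and all claims follow.

In any characteristic, for $j\ge1$ the bar complex of $\operatorname{Sym}N$ gives an exact sequence
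$$0\to\textstyle\bigwedge^jN\to N^{\otimes j}\to\dots\to\operatorname{Sym}^jN\to0.$$
This is a right resolution of length $j-1$ by sums of tensor products of symmetric powers. After tensoring with $\Bbbk[\widehat R]\otimes\chi$, these products have good filtrations, by the Cauchy filtration [Wey03, §2.3] and the tensor product theorem. So they have no higher cohomology [Jan03, II.4]. Hence the terms of the spectral sequence vanish for $i\ge\max(j,1)$. The only term of nonnegative total degree has $i=j=0$, which gives the vanishing and the surjectivity. ∎

Let $f:a\to b$ and $f':a'\to b'$ be path matrices of $Q$. A *bordered determinant* of a morphism $\phi:f\to f'$ is a section
$$\det\begin{pmatrix}U(\phi)&U(\pi_{f'})B\\ C\,U(\iota_f)&0\end{pmatrix}\tag{2}$$
of $\det U(f')\otimes\det U(f)^{-1}$. Here $B:\Bbbk^p\to V(a')$ is a coordinate inclusion, $C:V(b)\to\Bbbk^{p'}$ is a coordinate projection, and the matrix is square.

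**Lemma 3.2.** *If $\chi=\det U(f')\otimes\det U(f)^{-1}$ is admissible, then the bordered determinants generate the $A$-module $H^0(Z,\mathcal L_\chi)$.*

*Proof.* By Proposition 3.1, the sections are spanned by determinants (1) of the appropriate weight. Vertices with $r(v)=0$ may be ignored. After adding an identity block, the weight forces $s$ and $s'$ to be the non-frozen parts of $f$ and $f'$ plus a common summand $e$.

The span is unchanged if we keep only a dense set of matrices. So we may assume that the block $e\to e$ is invertible, and remove it by taking a Schur complement. Frozen summands can then be appended, each with an identity block in the border. Thus we may take $\phi:f\to f'$.

On $Z$, the two borders now factor through $U(\pi_{f'})$ and $U(\iota_f)$ by matrices over $A$, and $D$ is a matrix over $A$. Expand in the minors of $D$, and then use multilinearity in the border rows and columns. ∎

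**Proposition 3.3.** *The ring $A/I$ is Cohen–Macaulay, with graded canonical module $H^0(Z,\omega_Z)$. In characteristic zero, $I$ is generated by the $(r(f_X)+1)$-minors of the matrices $V(f_X)$.*

*Proof.* Lemma 3.2 with $f=f'=0$ shows that $H^0(Z,\mathcal O_Z)$ is a graded quotient of $A$. So the smooth scheme $Z$ is connected, hence irreducible. Propositions 2.1 and 3.1 now show that $q$ is birational onto $\overline O_M$, with $Rq_*\mathcal O_Z=\mathcal O_{\overline O_M}$. By Grothendieck duality, the dualizing complex of $\overline O_M$ is a shift of $Rq_*\omega_Z$. This is a sheaf by Proposition 3.1, which proves the first claim.

Now assume characteristic zero, and let $I'\subset I$ be the ideal generated by the minors. Send each path of $\Gamma$ with frozen ends to its value in $\mathcal A$. The block matrix of paths through $f_X$ is sent to a matrix factoring through $V(f_X)$. So Theorem 1.2(2) gives a ring map $\Bbbk[\widehat R]^H\to A/I'$.

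Apply the same theorem to $\Gamma$ with extra arrows $v\to v^+$. It shows that the image of $(\Bbbk[\widehat R]\otimes N)^H$ is generated by entries of relations between frozen vertices, and these map to zero. By Proposition 3.1, the projection $A\to A/I'$ therefore factors through $A/I$. Hence $I=I'$. ∎

## 4. Applications to minimal free resolutions

### 4.1. The regularity

Write $R=\bigoplus_{j\ge0}R_j$, where $R_j$ collects the arrows from height $j$ to height $j+1$. Let $M^{(j)}\in R_j$ be the component of $M$. Let $M_{>j}$ be the subrepresentation of $M$ on the vertices of height greater than $j$, and put $M_{\le j}=M/M_{>j}$.

The group $\operatorname{Aut}M_{\le j}\times\operatorname{Aut}M_{>j}$ acts on $R_j$. Let $O_j$ be the orbit of $M^{(j)}$, and let $c_j$ be its codimension. The stabilizer is $\operatorname{Aut}M$. A vector $\xi\in R_j^*$ conormal to $O_j$ at $M^{(j)}$ defines a bilinear form
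$$\beta_\xi:\operatorname{End}M_{\le j}\times\operatorname{End}M_{>j}\to\Bbbk,\qquad(\psi,\varphi)\mapsto\xi(\varphi M^{(j)}\psi).$$
Let $\rho_j$ be its rank for a general such $\xi$.

**Theorem 4.1.** *For every representation $M$ of a Dynkin quiver, the largest degree of a generator of the last term $F_c$ is $\sum_j(c_j+\rho_j)$, and*
$$\operatorname{reg}A/I=\sum_j(c_j+\rho_j)-c.$$

*Proof.* By Proposition 3.3, the complex $\operatorname{Hom}(F_\bullet,A(-\dim R))$ is a minimal resolution of $H^0(Z,\omega_Z)$ of length $c$. In particular, the regularity is attained at $F_c$. It therefore suffices to show that the least degree of a nonzero section of $\omega_Z$ is
$$\sum_j(\dim O_j-\rho_j).\tag{3}$$
By Proposition 2.1 and Lemma 3.2, we need only consider bordered determinants of morphisms $\phi=(g,h):\partial\to\partial'$.

*Step 1: the least degree for a fixed $\phi$.* Put $\mathfrak g=\bigoplus_x\operatorname{End}V_x$. The image of $M(\partial):\mathfrak g\to R$ is the tangent space $T$ of $O_M$. The source of $M(\partial')$ is $R^*$, by the trace pairing, and its kernel is $T^\perp$. Consider the subspace
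$$\Lambda=\{(M(\partial)\psi,\ M(g)\psi+\eta):\ \psi\in\mathfrak g,\ \eta\in T^\perp\}\ \subset\ W:=R\oplus R^*.$$
Equivalently, $\Lambda$ consists of the pairs $(w,u)$ with $w\in T$ and $M(h)w=M(\partial')u$.

Each coordinate of $W$ belongs to a copy of some $V_x$, and we give it the height of $x$. Thus $R_i$ has height $i+1$, and $R_i^*$ has height $i$. Let $W_{>j}$ be the span of the coordinates of height greater than $j$.

For a bordered determinant (2), let $\mathcal C$ consist of the coordinates of $R$ selected by $C$ and the coordinates of $R^*$ not selected by $B$. The determinant is nonzero at $M$ exactly when $\Lambda$ projects isomorphically onto $\Bbbk^{\mathcal C}$. Its degree is the total height of $C$ minus that of $B$, which equals
$$\operatorname{ht}\mathcal C-\sum_ii\dim R_i.$$

Such a set $\mathcal C$ has at least $\dim(\Lambda\cap W_{>j})$ elements of height greater than $j$. Choosing coordinates on the associated graded space of $\Lambda$ gives equality for all $j$ at once. These dimensions are the same at every point of the dense orbit $q^{-1}(O_M)$. Hence the least degree of a nonzero bordered determinant of $\phi$ is
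$$\sum_{j\ge0}\Bigl(\dim(\Lambda\cap W_{>j})-\sum_{i>j}\dim R_i\Bigr).\tag{4}$$

*Step 2: the intersections.* Put $\xi=M(g)(\mathrm{id}_M)\in T^\perp$, with components $\xi_j\in R_j^*$. The space $T\cap R_j$ is the tangent space of $O_j$. So $T^\perp$ projects onto the conormal space of $O_j$, and $\beta_{\xi_j}$ is defined.

We count the pairs $(\psi,\eta)$ that map into $W_{>j}$. The condition on the first component says that $\psi_{\le j}\in\operatorname{End}M_{\le j}$. Then $\psi_{\le j}$ defines a homomorphism $M\to M_{\le j}$. By naturality of $g$, the component of $M(g)\psi$ at an arrow $\alpha:x\to y$ with $\operatorname{ht}x\le j$ is $\psi_x\xi_\alpha$. So the condition on the second component is
$$\eta_\alpha=-\psi_x\xi_\alpha\qquad\text{whenever }\operatorname{ht}x\le j.$$

It remains to impose $\eta\in T^\perp$. The equations at vertices of height at most $j$ hold automatically, because $\xi\in T^\perp$ and $\psi_{\le j}$ is an endomorphism. Let $\eta'$ be the part of $\eta$ in $\bigoplus_{i>j}R_i^*$, and put $\mathfrak g_{>j}=\bigoplus_{\operatorname{ht}x>j}\operatorname{End}V_x$. The other equations read
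$$\eta'(\varphi M_{>j}-M_{>j}\varphi)=\xi_j(\varphi M^{(j)}\psi_{\le j})\qquad\text{for all }\varphi\in\mathfrak g_{>j}.$$
They are solvable exactly when $\beta_{\xi_j}(\psi_{\le j},-)=0$. In that case the solutions form an affine space of dimension
$$\sum_{i>j}\dim R_i-\dim\mathfrak g_{>j}+\dim\operatorname{End}M_{>j}.$$

The part $\psi_{>j}\in\mathfrak g_{>j}$ is arbitrary. The map $\mathfrak g\oplus T^\perp\to\Lambda$ has kernel isomorphic to $\operatorname{End}M$. Altogether, the $j$-th summand of (4) equals
$$\dim\operatorname{End}M_{\le j}-\operatorname{rank}\beta_{\xi_j}+\dim\operatorname{End}M_{>j}-\dim\operatorname{End}M=\dim O_j-\operatorname{rank}\beta_{\xi_j}.$$

*Step 3: varying $\phi$.* Every $\xi\in T^\perp$ occurs. Indeed, the formulas
$$g(\psi)_{\alpha:x\to y}=\psi_x\xi_\alpha,\qquad h(w)_y=\sum_{\alpha\text{ into }y}w_\alpha\xi_\alpha$$
define a morphism $\partial\to\partial'$, because $M(\partial')\xi=0$. A general $\xi\in T^\perp$ has $\operatorname{rank}\beta_{\xi_j}=\rho_j$ for all $j$. So the minimum of (4) over all $\phi$ is (3). ∎

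Let $O_j^\vee\subset R_j^*$ be the dual variety of $O_j$, that is, the closure of the union of its conormal spaces.

**Corollary 4.2.** *In characteristic zero,*
$$\operatorname{reg}A/I=\tfrac12\sum_j(c_j+\dim O_j^\vee)-c.$$
*If every vertex of $Q$ is a source or a sink, then $\operatorname{reg}A/I=\frac12(\dim O_M^\vee-c)$.*

*Proof.* Let $\mathfrak k=\operatorname{End}M_{\le j}\times\operatorname{End}M_{>j}$, and let $\xi$ be a general conormal vector. By generic smoothness, the tangent space of $O_j^\vee$ at $\xi$ is the conormal space plus $\mathfrak k\xi$. So $\dim O_j^\vee-c_j$ is the rank of the form $(u,u')\mapsto\xi(uu'M^{(j)})$ on $\mathfrak k$.

Write $u=(\psi,\varphi)$ and $u'=(\psi',\varphi')$. The terms $\varphi\varphi'M^{(j)}$ and $M^{(j)}\psi'\psi$ are tangent to $O_j$, so $\xi$ kills them. The form is therefore $-\beta_\xi(\psi,\varphi')-\beta_\xi(\psi',\varphi)$, which has rank $2\rho_j$.

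For a source–sink quiver, only $j=0$ contributes, and $O_0=O_M$. ∎

Now let $Q$ be the quiver $1\to2\to\dots\to n$. View $M$ as a list of segments $[p,q]$, one for each indecomposable summand, with repeated segments treated as distinct. Write $[p,q]\prec[p',q']$ if $p<p'\le q+1$ and $q<q'$.

For a segment $\Sigma$ of $M$ and an arrow $j\to j+1$, form a bipartite graph from the segments of $M$ contained in $\Sigma$. Its left vertices are those $\Delta$ containing $j$, and its right vertices are those $\Delta'$ containing $j+1$. Its edges are the pairs $\Delta\prec\Delta'$. Let $\nu_j(\Sigma)$ be the size of a maximum matching.

**Corollary 4.3.** *For the equioriented $\mathbb A_n$ quiver, in any characteristic,*
$$\operatorname{reg}A/I=\sum_{\Delta\prec\Delta'}|\Delta\cap\Delta'|+\sum_\Sigma\sum_{j=1}^{n-1}\nu_j(\Sigma).$$

*Proof.* Index the cuts by the arrows $j\to j+1$. The segments containing a vertex index a basis of the space at that vertex.

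The algebra $\operatorname{End}M_{\le j}$ acts on $V_j$ through the matrix units $\Delta\to\Sigma$ for which $\Sigma$ starts no later than $\Delta$. The algebra $\operatorname{End}M_{>j}$ acts on $V_{j+1}$ through the units $\Sigma\to\Delta'$ for which $\Sigma$ ends no earlier than $\Delta'$. Hence the conormal space of $O_j$ is the coordinate space on the pairs $\Delta\prec\Delta'$ with $j\in\Delta$ and $j+1\in\Delta'$.

Each pair $\Delta\prec\Delta'$ occurs for $|\Delta\cap\Delta'|+1$ values of $j$, and $c$ is the number of such pairs. So $\sum_jc_j-c$ is the first sum.

The form $\beta_\xi$ is block diagonal, with one block for each segment $\Sigma$ containing $j$ and $j+1$. The nonzero entries of this block are the independent coordinates of $\xi$ indexed by the edges of the graph for $\Sigma$. Its generic rank is therefore $\nu_j(\Sigma)$. ∎

**Example 4.1.** For pairs of matrices, let $m_{pq}$ be the multiplicity of $[p,q]$. König's theorem gives
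$$\begin{aligned}\operatorname{reg}A/I={}&m_{12}m_{23}+m_{12}\min(m_{11},m_{22})+m_{23}\min(m_{22},m_{33})\\&+m_{13}\min(m_{11}+m_{12},\ m_{22}+m_{23},\ m_{11}+m_{23})\\&+m_{13}\min(m_{22}+m_{12},\ m_{33}+m_{23},\ m_{33}+m_{12}).\end{aligned}$$
In [Lőr21, Example 4.1], we have $m_{11}=m_{22}=m_{33}=2$, $m_{12}=m_{23}=1$ and $m_{13}=0$. The formula gives $5$. This agrees with the last term $F_{13}$ found there, which is generated in degree $18$.

### 4.2. The minimal generators

We assume characteristic zero, except in Proposition 4.6.

Let $a=\bigoplus_xK_x\otimes x$ and $b=\bigoplus_yK_y\otimes y$ be nonzero objects of $\mathcal A$ with no common vertex, where the $K_x$ are multiplicity spaces. Put
$$W_n(a,b)=\textstyle\bigwedge^nV(a)\otimes\bigwedge^nV(b)^*.$$
The group $\prod\operatorname{GL}(K_x)$ acts on $W_n(a,b)$ and on $\mathcal A(a,b)$. By Lemma 1.1(1), this applies to $(a_X,b_X)$, and we then denote the group by $L_X$. For a path matrix $g$, let $g^0$ be its part of path length zero.

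For a non-projective indecomposable $X$, put $r_X=r(f_X)$. Let $\mathcal E_X$ be the $L_X$-module of forms $P$ of degree $r_X+1$ on $\mathcal A(a_X,b_X)$ that satisfy two conditions:

- **(i)** At each $f\not\cong f_X$, the form $P$ vanishes to order at least $r_X+1-r(f)$.
- **(ii)** For each vertex $e$ of $\Gamma$ with $r(e)=r_X$, we have $P(heg)=P(h^0eg^0)$ for all $g,h$ such that $heg\in\mathcal A(a_X,b_X)$.

Condition (i) concerns finitely many orbits, and condition (ii) concerns finitely many $e$.

**Theorem 4.4.** *For every representation $M$ of a Dynkin quiver, $F_1=A\otimes I/\mathfrak mI$, where as a $G$-module*
$$I/\mathfrak mI\ \cong\ \bigoplus_X\operatorname{Hom}_{L_X}\bigl(\mathcal E_X,\ W_{r_X+1}(a_X,b_X)\bigr).$$
*The sum is over the non-projective indecomposables. Each irreducible constituent of the summand for $X$ is a tensor product of Schur functors of the $V_x$ or $V_x^*$, with exactly $\dim K_x$ columns at $x$.*

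The proof converts minors into powers of linear forms. It then uses the duality between such powers and multiple points, as in [AP10].

Fix $a,b$ as above and put $\mathsf S=\operatorname{Sym}\mathcal A(a,b)$. For a vertex $e$ of $\Gamma$, define subspaces of $\mathsf S_{r(e)+1}$ by
$$T_e=\operatorname{span}\{(heg)^{r(e)+1}\},\qquad T_e^+=\operatorname{span}\{(heg)^{r(e)+1}-(h^0eg^0)^{r(e)+1}\}.$$
Put $\mathsf J=\sum_e\mathsf ST_e$ and $\mathsf D=\sum_e(\mathsf S_+T_e+T_e^+)$.

**Lemma 4.5.** *There is a $\prod\operatorname{GL}(K_x)$-equivariant isomorphism*
$$\operatorname{Hom}_G(W_n(a,b),I/\mathfrak mI)\cong\mathsf J_n/\mathsf D_n.$$

*Proof.* Sending $f^n$ to the $n$-minors of $V(f)$ defines a linear map
$$\sigma:\mathsf S_n\to\operatorname{Hom}_G(W_n(a,b),A).$$
The target consists of the invariant functions of $V$, of $n$ vectors in $V(a)$ and of $n$ covectors on $V(b)$ that are multilinear and alternating in both sets.

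Apply Theorem 1.2(2) to $Q$, with one frozen vertex added for each vector and covector, and antisymmetrize. This shows that $\sigma$ is onto, with kernel $\sum_x(\mathsf ST_{1_x})_n$. Since $a$ and $b$ have no common vertex, $T_{1_x}=T_{1_x}^+$. So the kernel lies in $\mathsf D_n$.

Let $e=f_Y$ and $k=r(e)+1$, and let $I_e$ be the ideal of $k$-minors of $V(e)$. By semisimplicity, a $G$-map $W_n(a,b)\to I_e$ lifts to $A\otimes W_k(a_Y,b_Y)$. By Theorem 1.2(2), such lifts are spanned by contractions along paths.

There are no paths from $b_Y$ to $a_Y$. So each contraction consists of $k$ morphisms $a\to a_Y$, $k$ morphisms $b_Y\to b$, and $n-k$ morphisms $a\to b$. After composing with the minors, these contractions give the polarizations of $\sigma((heg)^kf^{n-k})$.

A contraction has coefficients in $\mathfrak m$ when its total path length is positive, and constant coefficients otherwise. Hence
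$$\operatorname{Hom}_G(W_n,I_e)=\sigma((\mathsf ST_e)_n),\qquad\operatorname{Hom}_G(W_n,\mathfrak mI_e)=\sigma((\mathsf S_+T_e+T_e^+)_n).$$
Now sum over $e$, using Proposition 3.3. ∎

*Proof of Theorem 4.4.* Cauchy's formula gives $W_n(a,b)=\bigoplus_\gamma V_\gamma\otimes K_\gamma$. Here $\gamma$ is a tuple of partitions, and
$$V_\gamma=\bigotimes_{x\text{ in }a}\mathbb S_{\gamma_x'}V_x\otimes\bigotimes_{y\text{ in }b}\mathbb S_{\gamma_y'}V_y^*,\qquad K_\gamma=\bigotimes_{x\text{ in }a}\mathbb S_{\gamma_x}K_x\otimes\bigotimes_{y\text{ in }b}\mathbb S_{\gamma_y}K_y^*.$$
Call $\gamma$ *full* if each $\gamma_x$ has exactly $\dim K_x$ rows.

By Proposition 3.3, every constituent of $I/\mathfrak mI$ is some $V_\gamma$. It is full for a unique triple $(a,b,n)$. By Lemma 4.5, its multiplicity is that of $K_\gamma^*$ in $\mathsf J_n/\mathsf D_n$. So we must compute the full part of $\mathsf J_n/\mathsf D_n$.

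Let $\mathsf S'\subset\mathsf S_n$ be the sum of the non-full isotypic components. It is spanned by the powers $f^n$ for which $f$ has a zero row or column, in suitable bases of the $K_x$. We claim that
$$(f^{r(f)+1}\mathsf S)_n\subset\mathsf D_n+\mathsf S'\qquad\text{for decomposable }f.\tag{5}$$

Write $f=\sum_ih_ie_ig_i$, where the $e_i$ are the summands of $f$ that are vertices of $\Gamma$. Since $r(f)=\sum r(e_i)$, each term in the expansion of $f^{r(f)+1}$ is divisible by some $(h_ie_ig_i)^{r(e_i)+1}$. If $r(e_i)+1<n$, its multiples of degree $n$ lie in $\mathsf D_n$. If $r(e_i)+1=n$, the power is congruent modulo $\mathsf D_n$ to $(h_i^0e_ig_i^0)^n$. This lies in $\mathsf S'$, because the source or the target of $e_i$ is smaller than that of $f$. This proves (5).

If all elements of $\mathcal A(a,b)$ are decomposable, then (5) and $r(heg)\le r(e)$ show that the full part is zero.

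Otherwise $(a,b)=(a_X,b_X)$ for some $X$. Since $\operatorname{Ext}^1(X,X)=0$, the path matrices isomorphic to $f_X$ form a dense open subset of $\mathcal A(a,b)$. In particular, $X$ is unique, all other $f$ are decomposable, and $r(f)\le r_X$ for all $f$. There are three cases.

- If $n\le r_X$, every $heg$ with $r(e)<n$ is decomposable. By (5), the full part is zero.
- If $n>r_X+1$, then $\mathsf D_n=\mathsf S_n$, since density gives $T_{f_X}=\mathsf S_{r_X+1}$.
- If $n=r_X+1$, then $\mathsf J_n=\mathsf S_n$, and the full part is $\mathsf S_n/(\mathsf D_n+\mathsf S')$.

In the last case,
$$\mathsf D_n+\mathsf S'=\sum_{f\not\cong f_X}(f^{r(f)+1}\mathsf S)_n+\sum_{r(e)=r_X}T_e^+.$$
The inclusion $\supset$ is (5). Conversely, the first sum contains $\mathsf S'$, and it contains $(\mathsf S_+T_e)_n$ whenever $r(e)<r_X$.

A form $P$ of degree $n$ annihilates $(f^{k+1}\mathsf S)_n$ exactly when it vanishes to order at least $n-k$ at $f$. It annihilates $T_e^+$ exactly when (ii) holds for $e$. So the dual of the full part is $\mathcal E_X$, and the theorem follows. ∎

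In type $\mathbb A$ the generators can be listed directly. An *interval* $J$ is a connected subquiver with at least one arrow. Let $\omega_1,\dots,\omega_k$ be its maximal paths. They are the entries of a path matrix $f_J$ from the sources of $J$ to its sinks. Put $r_J=r(f_J)$.

A minor of $V(f_J)$ has *type* $t\in\mathbb N^k$ if the number of rows or columns that it takes at each source or sink $z$ is the sum of the $t_i$ over the paths $\omega_i$ with endpoint $z$. Every nonzero minor has a unique type, and it has degree $t_i$ in the block $\omega_i$. For an interval $J'\subset J$, let $t(J')$ be the sum of the $t_i$ for which $\omega_i$ shares an arrow with $J'$.

**Proposition 4.6.** *Let $Q$ be of type $\mathbb A$, with any orientation and in any characteristic. A minimal generating set of $I$ is formed by the minors of the matrices $V(f_J)$ whose types satisfy*
$$t(J)=r_J+1,\qquad t(J')\le r_{J'}\quad\text{for all intervals }J'\subsetneq J.\tag{6}$$

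*Proof.* The $f_J$ are exactly the $f_X$, and their $(r_J+1)$-minors generate $I$ in every characteristic [RZ13]. By Laplace expansion and the Cauchy–Binet formula, a minor of type $t$ lies in the ideal of $t(J')$-minors of $V(f_{J'})$. By induction on $J$, the minors satisfying (6) generate $I$.

Suppose that (6) holds and $t_i=0$. Removing $\omega_i$ splits $J$ into $J'$ and $J''$, where a single vertex is given rank zero. The matrix $f_J$ is block triangular with diagonal blocks $f_{J'}$ and $f_{J''}$. Thus $t(J)\le r_{J'}+r_{J''}\le r_J$, a contradiction. So all $t_i$ are positive.

Grade $A$ by the arrows of $Q$. Suppose that $(J',t')$ and $(J,t)$ both satisfy (6), and that the multidegree of the first is at most that of the second. Then $J'\subset J$ and $r_{J'}+1\le t(J')$. This forces $J'=J$ and $t'=t$. So it suffices to show that the minors of one type are linearly independent.

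They have distinct torus weights. They are nonzero, because (6) gives $t_i\le d_x$ at each interior vertex $x$ of $\omega_i$, so each takes the value $\pm1$ on suitable partial permutation matrices. ∎

For the equioriented quiver, put $r_{pp}=d_p$. Then the minimal generators are the $(r_{pq}+1)$-minors of the composite $V_p\to V_q$, for those $p<q$ with $r_{pq}<\min(r_{p+1,q},r_{p,q-1})$. The case $n=3$ is [Lőr21, Theorem 4.2].

**Example 4.2.** Consider the $\mathbb D_4$ quiver with maps $M_i:V_i\to V_0$, $i=1,2,3$. Let $r_i$, $r_{ij}$ and $r_{123}$ be the dimensions of the corresponding sums of images. Let $X$ be the indecomposable with
$$M(f_X)=\begin{pmatrix}M_1&M_2&0\\ M_1&0&M_3\end{pmatrix}.$$
Then $\mathcal A(a_X,b_X)$ is the space of triples $(f_1,f_2,f_3)$ of vectors in a plane. The possible constituents are
$$\textstyle\bigwedge^{p_1}V_1\otimes\bigwedge^{p_2}V_2\otimes\bigwedge^{p_3}V_3\otimes\mathbb S_{(q_1,q_2)'}V_0^*,\qquad p_1+p_2+p_3=q_1+q_2=r_X+1.$$

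Let $z_i$ be the slope of $f_i$, and let $\{i,j,k\}=\{1,2,3\}$. The corresponding highest weight forms are the binary forms of degree $q_2$ in the differences of the slopes that are divisible by each $(z_i-z_j)^{\max(0,\,q_2-p_k)}$.

Condition (ii) adds nothing to (i) here. Condition (i) requires $p_i\le r_i$, $q_1\le r_{123}$, and vanishing to order at least $p_i+p_j-r_{ij}$ along $z_i=z_j$. When the first two inequalities hold, the multiplicity in $F_1$ is therefore
$$\max\Bigl(0,\ q_2+1-\sum_{k=1}^3\max(0,\ q_2-p_k,\ p_i+p_j-r_{ij})\Bigr).$$

For instance, let $M$ be the sum of the indecomposable of dimension $(1,1,1;1)$ and $w\ge1$ copies of the one of dimension $(1,1,1;2)$. Taking $p_i=w+1$ and $(q_1,q_2)=(2w+1,w+2)$ gives multiplicity $w$. So the multiplicities in $F_1$ are unbounded, whereas in type $\mathbb A$ they are at most one.
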